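\documentclass[12pt]{article}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\begin{document}

\title{Exact Exponential Decay for the Periodic Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that gap solitons of periodic nonlinear Schr\"odinger equations have a finite exponential rate of decay in every dimension. The upper and lower bounds agree up to a power of the distance. For a generic power nonlinearity the rate is that of the Green function, for all solutions and all gap frequencies at once.
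\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper concerns localized solutions of the equation
\begin{equation}\label{nls}
-\Delta u+V(x)u=\pm f(x,u),\qquad x\in\R^N,
\end{equation}
whose coefficients are $\Z^N$-periodic. They describe gap solitons in photonic crystals and in optical lattices. Put $L=-\Delta+V$. The principal result of A.~Pankov \cite[Theorem~1]{P} says that a nontrivial, exponentially decaying solution exists if $f$ is superlinear and subcritical and $0$ lies in a spectral gap of $L$. Our aim is to determine the decay exactly.

The existence part of that theorem goes back to \cite{TW,KS} and has been extended many times, see for instance \cite{SW}. Much less is known about the decay. The estimates in \cite{P,P2} are upper bounds, with a rate expressed through the distance from $0$ to the spectrum as in the linear theory \cite{CT,BCH}. Precise results are available for constant $V$ (R.~Froese and I.~Herbst \cite{FH}; see \cite{HS} for operators of higher order) and for positive solutions when $L$ is positive definite (N.~Ackermann and E.~N.~Dancer \cite{AD}). In a finite gap neither the commutator method of \cite{FH} nor the maximum principle applies. The asymptotics of the Green function has been found there for energies near a nondegenerate edge \cite{KKR}.

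For $N\ge2$ it was not known, as far as we are aware, whether a gap soliton can decay faster than every exponential. This is an instance of the Landis problem. The results for general bounded potentials exclude only the decay $\exp(-C|x|^{4/3})$ (V.~Z.~Meshkov \cite{Me}) and, in the plane, $\exp(-C|x|\log^{1/2}|x|)$ (A.~Logunov, E.~Malinnikova, N.~Nadirashvili and F.~Nazarov \cite{LMNN}), with large $C$. Related linear periodic problems are studied in \cite{KV}, on a half-space in \cite{E}, and on the lattice in \cite{LMT}.

Let $F(x,u)=\int_0^uf(x,s)\,ds$, and let $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ otherwise. The hypotheses of \cite{P} are as follows.
\begin{description}
\item[$(i)$] {\em $V$ is real, bounded, measurable and $\Z^N$-periodic.}
\item[$(ii)$] {\em $f$ is a Carath\'eodory function, $\Z^N$-periodic in $x$.}
\item[$(iii)$] {\em $|f(x,u)|\le C(1+|u|^{p-1})$ for some $p\in(2,2^*)$.}
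\item[$(iv)$] {\em $f(x,u)=o(|u|)$ as $u\to0$, uniformly in $x$.}
\item[$(v)$] {\em $0<qF(x,u)\le uf(x,u)$ for some $q>2$ and all $u\ne0$.}
\item[$(vi)$] {\em $0\notin\sigma(L)$, and $\inf\sigma(L)<0$ if the sign in (\ref{nls}) is `$-$'.}
\end{description}
We add one condition.
\begin{description}
\item[$(vii)$] {\em $|f(x,u)|\le C|u|^{1+\delta}$ for $|u|\le1$, with some $\delta\in(0,1]$.}
\end{description}
It follows from the others whenever $f(x,\cdot)$ is Lipschitz near $0$, uniformly in $x$. Indeed, if $c$ is the Lipschitz constant, then $(v)$ gives $f(x,u)^2\le2cF(x,u)\le C|u|^q$ for small $u$. In particular $(vii)$ holds in all the results of \cite{P} on ground states. It cannot simply be omitted (Remark~\ref{example}).

Decay in a crystal depends on the direction, so we measure it by a convex set. Let $\Omega_u$ be the interior of
$$
\{\eta\in\R^N:\ e^{\eta\cdot x}u(x)\ \mbox{is bounded}\},
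$$
and let $\rho_u(x)=\sup\{\eta\cdot x:\eta\in\Omega_u\}$. The corresponding linear object comes from the {\em Fermi variety\/} $\cF$. This is the set of those $k\in\C^N$ for which $L\psi=0$ has a nonzero solution $\psi=e^{ik\cdot x}\phi(x)$ with periodic $\phi$. The set $\im\cF\subset\R^N$ is closed, and it misses the origin exactly when $0\notin\sigma(L)$. In that case we denote by $\Omega_L$ the component of $\R^N\setminus\im\cF$ containing the origin. It describes the decay of the Green function of $L$. We write $\langle x\rangle=1+|x|$.

\begin{Theorem}\label{main}
Under assumptions $(i)$--$(vi)$ equation (\ref{nls}) has nontrivial solutions in $H^1(\R^N)$. Every such solution $u$ is continuous and satisfies $\Omega_L\subset\Omega_u$. If $(vii)$ holds as well, then

(a) $\Omega_u$ is bounded and $\partial\Omega_u\subset\im\cF$;

(b) $|u(x)|\le C\langle x\rangle^me^{-\rho_u(x)}$ for some $C$ and $m$;

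(c) for every $\eta\in\partial\Omega_u$ there is $m$ such that, for all large $R$,
$$
\max_{R\le|x|\le R+1}e^{\eta\cdot x}|u(x)|\ge R^{-m}.
$$
In particular $\gamma(u):=\dist(0,\partial\Omega_u)$ is positive and finite, and for some $m$ and all large $R$
\begin{equation}\label{twosided}
R^{-m}e^{-\gamma(u)R}\le\max_{R\le|x|\le R+1}|u(x)|\le R^me^{-\gamma(u)R}.
\end{equation}
\end{Theorem}

Existence and continuity are quoted from \cite{P}, and the inclusion $\Omega_L\subset\Omega_u$ is a form of the Combes--Thomas estimate. Statements (a)--(c) are the new part. We prove them for all exponentially decaying solutions of $Lu=Wu$, where $W$ is an arbitrary exponentially decaying potential. In particular, such equations have no nontrivial superexponentially decaying solutions in any dimension.

One would like to have $\Omega_u=\Omega_L$, so that the decay can be computed from the linear problem alone. We do not prove this for every $f$. We prove it for a generic power nonlinearity, with no restriction on the potential, the frequency or the solution. Let $\T^N=\R^N/\Z^N$.

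\begin{Theorem}\label{generic}
Let $V_0,V_1$ satisfy $(i)$, let $L_\lambda=-\Delta+V_0+\lambda V_1$ and $2<p<2^*$. There is a residual set of real functions $h\in C(\T^N)$ with the following property. For every $\lambda\in\R$ with $0\notin\sigma(L_\lambda)$, every nontrivial real solution $u\in H^1(\R^N)$ of
\begin{equation}\label{power}
L_\lambda u=h(x)|u|^{p-2}u
\end{equation}
satisfies (a)--(c) with $\Omega_u=\Omega_{L_\lambda}$.
\end{Theorem}

Sections~\ref{s1} and \ref{s2} contain the linear tools. Theorem~\ref{main} is proved in Sections~\ref{s3} and \ref{s4}, and Theorem~\ref{generic} in Section~\ref{s5}. In Section~\ref{s6} we show that $\gamma(u)$ always belongs to a discrete set determined by $V$. Section~\ref{s7} deals with photonic crystals.

\section{Floquet theory}\label{s1}

A general reference for this section is \cite{K}. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and the inner product of $L^2(\T^N)$. We write $k=\kappa+i\eta$ and $K=[-\pi,\pi]^N$. The {\em tube over\/} $\Omega\subset\R^N$ is the set $\R^N+i\Omega$. The Floquet transform of $v$ is
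$$
\hat v(k)(x)=\sum_{n\in\Z^N}v(x+n)e^{-ik\cdot(x+n)}.
$$
The function $e^{ik\cdot x}\hat v(k)(x)$ is $2\pi\Z^N$-periodic in $k$. If $e^{\eta\cdot x}v\in L^2(\R^N)$, then
\begin{equation}\label{parseval}
\begin{split}
v(x)&=(2\pi)^{-N}\int_Ke^{ik\cdot x}\hat v(k)(x)\,d\kappa,\\
\|e^{\eta\cdot x}v\|^2_{L^2}&=(2\pi)^{-N}\int_K\|\hat v(k)\|^2\,d\kappa.
\end{split}
\end{equation}
Suppose that $\hat v$ extends holomorphically to the tube over a connected open set. By Cauchy's theorem the first integral does not depend on $\eta$ in this set. Hence $e^{\eta\cdot x}v\in L^2$, and (\ref{parseval}) holds, for all such $\eta$.

We have $\widehat{Lv}(k)=L(k)\hat v(k)$, where
$$
L(k)=(-i\nabla+k)^2+V
$$
has domain $H^2(\T^N)$. This operator is invertible exactly when $k\notin\cF$. Its transpose is $L(-k)$, so $\cF=-\cF$.

Write $L(k)=(I+A(k))(1-\Delta)$. Then $A(k)$ is a polynomial of degree two in $k$ with values in the Schatten class of order $N+1$. Let $D(k)=\det_{N+1}(I+A(k))$ be the regularized determinant. By Carleman's inequalities \cite[Section~XI.9]{DS}, both $|D|$ and the norm of $D(I+A)^{-1}$ are at most $\exp(C(1+\|A\|_{N+1})^{N+1})$. Thus $D$ is an entire function with zero set $\cF$, and there is an entire operator function $B$ such that
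\begin{equation}\label{det}
B(k)L(k)=D(k)I,\qquad |D(k)|+\|B(k)\|\le\exp(C\langle k\rangle^s).
\end{equation}
Here and below $s=2N+2$.

We use two classical facts about functions with $|\Delta u|\le C|u|$. First, their $H^2$ and $C^{1,1/2}$ norms on a ball are controlled by the $L^2$ norm on a larger ball. So $\Omega_u$ may equally be defined by the condition $e^{\eta\cdot x}u\in L^2$. Second, such a function vanishes identically if it vanishes on an open set (unique continuation).

\begin{lemma}\label{CT}
Let $0\notin\sigma(L)$. Then $\Omega_L$ is convex, and for $\eta\in\Omega_L$ the operator $e^{\eta\cdot x}L^{-1}e^{-\eta\cdot x}$ is bounded from $H^{-1}(\R^N)$ to $H^1(\R^N)$. If $u\in H^1(\R^N)$ and $Lu=Wu$, where $W$ is bounded and tends to $0$ at infinity, then $\Omega_L\subset\Omega_u$.
\end{lemma}

{\em Proof\/}. By Bochner's tube theorem $1/D$ extends holomorphically to the tube over the convex hull of $\Omega_L$. So $D$ has no zeros there, and $\Omega_L$ is convex. For $g\in C_0^\infty$ the transform of $L^{-1}g$ is $L(k)^{-1}\hat g(k)$. It is holomorphic in the tube over $\Omega_L$. The operators $L(k)^{-1}:H^{-1}(\T^N)\to H^1(\T^N)$ are uniformly bounded for $k\in K+i\eta$, and the second statement follows from (\ref{parseval}).

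Finally, write
$$
u=L^{-1}(1_{\{|x|\le R\}}Wu)+L^{-1}(1_{\{|x|>R\}}Wu).
$$
For large $R$ the operator $L^{-1}1_{\{|x|>R\}}W$ is a contraction both in $L^2$ and in $L^2\cap e^{-\eta\cdot x}L^2$. The Neumann series shows that $u$ belongs to the second space.\eproof

\section{Two estimates on the torus}\label{s2}

Put $M=\|V\|_{L^\infty}+1$. The first estimate is due to L.~E.~Thomas \cite{T}. We need it along every lattice direction, with the same constants.

\begin{lemma}\label{thomas}
Let $b\in\Z^N$, $\tau\ge M/2$ and $\dist(b\cdot\kappa,2\pi\Z)\ge\pi/2$. Then $L(\kappa+i\tau b)$ has an inverse of norm at most $1$.
\end{lemma}

{\em Proof\/}. The operator $(-i\nabla+k)^2$ is normal, with eigenvalues $(k+2\pi n)^2$, $n\in\Z^N$. Their imaginary parts $2\tau b\cdot(\kappa+2\pi n)$ have modulus at least $\pi\tau\ge M$.\eproof

In particular $D\not\equiv0$. The second estimate holds at all points, including those of $\cF$, but its constant is large. It is a division lemma of the kind used by Malgrange \cite{Ma} for constant coefficients; for periodic operators compare \cite{K,KV}.

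\begin{lemma}\label{division}
Let $0<\sigma\le1$, and let $U$ be an $H^2(\T^N)$-valued function holomorphic near the closed ball $|k'-k|\le\sigma$. Then
$$
\|U(k)\|\le\Big(\frac{2\langle k\rangle}{\sigma}\Big)^{C\langle k\rangle^s}\max_{|k'-k|\le\sigma}\|L(k')U(k')\|,
$$
where $C$ depends only on $V$.
\end{lemma}

{\em Proof\/}. We use Cartan's estimate \cite[Chapter~I, Theorem~11]{Le}. If $\varphi$ is entire, $\varphi(0)=1$ and $0<\varepsilon\le1$, then
$$
\log|\varphi(\zeta)|\ge-\Big(2+\log\frac{3e}{2\varepsilon}\Big)\log\max_{|z|=2eR}|\varphi(z)|
$$
for $|\zeta|\le R$ outside a family of discs whose radii add up to at most $4\varepsilon R$.

Fix $k_*$ with $D(k_*)\ne0$. Apply the estimate to $D/D(k_*)$ on a complex line through $k_*$ and $k$, with $R=|k-k_*|+1$ and $\varepsilon=\sigma/(16R)$. The diameters of the exceptional discs add up to at most $\sigma/2$. Hence some circle in this line, with center $k$ and radius less than $\sigma$, avoids them. By (\ref{det}), on this circle $\|B\|/|D|\le(2\langle k\rangle/\sigma)^{C\langle k\rangle^s}$ and $U=D^{-1}BLU$. It remains to apply the maximum principle to $U$.\eproof

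\section{Absence of superexponential decay}\label{s3}

In this section and the next we consider a function $u\in H^2_{\mathrm{loc}}(\R^N)$, $u\not\equiv0$, such that
\begin{equation}\label{hyp}
|u(x)|\le Ce^{-r|x|},\qquad |Lu(x)|\le Ce^{-r|x|}|u(x)|
\end{equation}
for some $r\in(0,1]$. Only $(i)$ is assumed. Put $g=Lu$, and let $B_r$ be the open ball of radius $r$ about $0$. Then $B_r\subset\Omega_u$. The function $\hat u$ is holomorphic in the tube over $\Omega_u$, and $\hat g$ in the tube over $\Omega_u+B_r$. Define
$$
\Psi(\eta)=\log\max_{\kappa\in\R^N}\|\hat u(\kappa+i\eta)\|,\qquad\eta\in\Omega_u.
$$
By the three lines theorem $\Psi$ is convex, and (\ref{parseval}) gives
\begin{equation}\label{L2}
\|e^{\eta\cdot x}u\|_{L^2}\le e^{\Psi(\eta)}.
\end{equation}
Let $Q=[0,1]^N$. If $\eta\in\Omega_u$ and $|\im k-\eta|\le r/2$, then (\ref{hyp}) and (\ref{L2}) yield
\begin{equation}\label{gain}
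\|\hat g(k)\|\le C\sum_ne^{-r|n|/2}\|e^{\eta\cdot x}u\|_{L^2(Q+n)}\le Ce^{\Psi(\eta)}.
\end{equation}

\begin{Theorem}\label{bounded}
If $u\not\equiv0$ satisfies (\ref{hyp}), then $\Omega_u$ is bounded.
\end{Theorem}

{\em Proof\/}. Suppose not. Since $\Omega_u$ is open and convex, it contains $\R_+\nu+B_r$ for some unit vector $\nu$, where $\R_+=[0,\infty)$. Multiplying $u$ by a constant, we arrange that $\Psi(0)=0$. Put $\sigma=r/4$ and $\Pi=\R_+\nu+B_\sigma$. We first bound $\Psi$ by a polynomial on $\Pi$, and then lower the degree to one along a sequence of lattice points.

Let $\eta,\eta'\in\Pi$ and $|\eta-\eta'|\le\sigma$. Lemma~\ref{division} at the points of $K+i\eta'$, together with (\ref{gain}), gives $\Psi(\eta')\le\Psi(\eta)+C\langle\eta'\rangle^{s+1}$. Moving along a segment from the origin in steps of length at most $\sigma$, we obtain
\begin{equation}\label{poly}
\Psi(\eta)\le C\langle\eta\rangle^{s+2},\qquad\eta\in\Pi.
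\end{equation}

Next let $\eta=Mb$ with $b\in\Z^N$. Suppose that $2\eta\in\Omega_u$ and that $t=|\eta|$ is large. Writing $\Psi_+=\max(\Psi,0)$, we claim that
\begin{equation}\label{step}
\Psi_+(\eta)\le Ct+Ct^{-1}\Psi_+(2\eta),
\end{equation}
with $C$ independent of $b$. We may assume that $\Psi(\eta)>0$. Choose $\kappa$ at which the maximum defining $\Psi(\eta)$ is attained, and consider the disc
$$
k(\zeta)=\kappa+i\eta+\zeta\,\frac b{|b|^2},\qquad|\zeta|\le2\pi.
$$
On it $\im k(\zeta)=(1+\mu)\eta$ with $|\mu|\le2\pi M/t^2$. The function $\varphi(\zeta)=\log\|\hat u(k(\zeta))\|$ is subharmonic, and $\varphi(0)=\Psi(\eta)$. Since $\Psi$ is convex on $[0,2\eta]$, on the whole disc we have
\begin{equation}\label{everywhere}
\varphi(\zeta)\le\Psi(\eta)+Ct^{-2}\Psi_+(2\eta).
\end{equation}
Let $G$ be the part of the square $|\re\zeta|,|\im\zeta|\le\pi$ on which
$$
\dist(b\cdot\kappa+\re\zeta,2\pi\Z)\ge\pi/2.
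$$
Its area is $2\pi^2$, which is the fraction $1/(2\pi)$ of the area of the disc. For $\zeta\in G$ Lemma~\ref{thomas} gives $\|\hat u(k(\zeta))\|\le\|\hat g(k(\zeta))\|$. The point $(1-\sigma/t)\eta$ is within $r/2$ of $\im k(\zeta)$. So (\ref{gain}) and convexity give
\begin{equation}\label{good}
\varphi(\zeta)\le C+\Psi\big((1-\sigma/t)\eta\big)\le C+(1-\sigma/t)\Psi(\eta),\qquad\zeta\in G.
\end{equation}
Inserting (\ref{everywhere}) and (\ref{good}) into the mean value inequality for $\varphi$, we get
$$
\frac{\sigma}{2\pi t}\,\Psi(\eta)\le C+Ct^{-2}\Psi_+(2\eta).
$$
This is (\ref{step}).

By Dirichlet's approximation theorem there are $\eta_j\in M\Z^N$ such that $t_j=|\eta_j|\to\infty$ and $\dist(\eta_j,\R_+\nu)\to0$. For large $j$ the points $\eta_j,2\eta_j,\dots,2^{s+1}\eta_j$ lie in $\Pi$. Using (\ref{step}) $s+1$ times and then (\ref{poly}), we find that
$$
\Psi(\eta_j)\le Ct_j+Ct_j^{-s-1}\Psi_+(2^{s+1}\eta_j)\le C_1t_j.
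$$
By (\ref{L2}), $\|e^{\eta_j\cdot x-C_1t_j}u\|_{L^2}\le1$. Since $\eta_j/t_j\to\nu$, the function $u$ vanishes on the half-space $\nu\cdot x>C_1$. This contradicts unique continuation.\eproof

\section{Two-sided estimates}\label{s4}

We keep assumption (\ref{hyp}). Above each point of $\partial\Omega_u$ the transform $\hat u$ has a pole, in the following sense.

\begin{lemma}\label{pole}
For every $\eta_0\in\partial\Omega_u$ there are $k_0\in K+i\eta_0$ and $\phi\in L^2(\T^N)$ such that $(B\hat g,\phi)$ is not divisible by $D$ in the ring of holomorphic germs at $k_0$. In particular $k_0\in\cF$.
\end{lemma}

{\em Proof\/}. Suppose the contrary, and fix $k_0\in K+i\eta_0$. The Weierstrass division formula is a Cauchy integral, so it applies to vector-valued functions. In suitable linear coordinates it gives $B\hat g=DU+P$ in a polydisc about $k_0$, where $U$ is holomorphic and $P$ is the remainder. By uniqueness of scalar division, each function $(P,\phi)$ vanishes near $k_0$, hence in the whole polydisc. Thus $P=0$.

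It follows that $L(k)^{-1}\hat g(k)$ has only removable singularities near the compact set $K+i\eta_0$. By periodicity the same holds in the tube over a ball about $\eta_0$. This function extends $\hat u$. So $e^{\eta\cdot x}u\in L^2$ for all $\eta$ in that ball, and $\eta_0\in\Omega_u$, a contradiction.\eproof

\begin{Theorem}\label{linear}
If $u\not\equiv0$ satisfies (\ref{hyp}), then statements (a)--(c) of Theorem~\ref{main} hold for $u$.
\end{Theorem}

{\em Proof\/}. Statement (a) follows from Theorem~\ref{bounded} and Lemma~\ref{pole}.

The closure of $\Omega_u$ is a compact subset of $\Omega_u+B_r$, so $\hat g$ is bounded on the tube over $\Omega_u$. Let $0<\varepsilon\le1$ and $\eta\in(1-\varepsilon)\Omega_u$. Then $\eta+B_{\varepsilon r}\subset\Omega_u$. Lemma~\ref{division} with $\sigma=\varepsilon r/2$ gives $e^{\Psi(\eta)}\le C\varepsilon^{-m}$, with $C$ and $m$ independent of $\eta$ and $\varepsilon$. By (\ref{L2}) and the local estimate,
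$$
|u(x)|\le C\varepsilon^{-m}e^{-(1-\varepsilon)\rho_u(x)}.
$$
The choice $\varepsilon=1/\langle x\rangle$ proves (b).

Let $\eta_0\in\partial\Omega_u$, and take $k_0$ and $\phi$ from Lemma~\ref{pole}. The ring of holomorphic germs at $k_0$ is local and Noetherian. Let $\mathfrak m$ be its maximal ideal and $\mathfrak a$ the ideal generated by $D$. Krull's intersection theorem says that $\mathfrak a=\bigcap_l(\mathfrak a+\mathfrak m^{l+1})$. So $(B\hat g,\phi)\notin\mathfrak a+\mathfrak m^{l+1}$ for some $l$. Hence there is a linear combination $\Lambda$ of derivatives at $k_0$, of order at most $l$, which vanishes on $\mathfrak a$ and equals $1$ on $(B\hat g,\phi)$. Put $\ell(v)=\Lambda(B\hat v,\phi)$. Then $\ell(g)=1$ and
\begin{equation}\label{ell}
|\ell(v)|\le C\,\|\langle x\rangle^{l+N+1}e^{\eta_0\cdot x}v\|_{L^\infty}.
\end{equation}
If $v\in H^2$ has compact support, then $\hat v$ is entire, and (\ref{det}) gives $\ell(Lv)=0$.

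Take cut-off functions $\chi_R$ with uniformly bounded derivatives, equal to $1$ for $|x|\le R+1/3$ and to $0$ for $|x|\ge R+2/3$. The identity $\ell(L(\chi_Ru))=0$ reads
$$
\ell(2\nabla\chi_R\cdot\nabla u+u\Delta\chi_R)=\ell(\chi_Rg).
$$
By (b) and (\ref{hyp}), $e^{\eta_0\cdot x}g$ decays exponentially. So the right-hand side tends to $1$ as $R\to\infty$. By (\ref{ell}) and the local gradient estimate, the modulus of the left-hand side is at most
$$
CR^{l+N+1}\max_{R\le|x|\le R+1}e^{\eta_0\cdot x}|u(x)|.
$$
This proves (c).\eproof

{\em Proof of Theorem~\ref{main}\/}. A nontrivial solution exists by \cite[Theorem~1]{P}. Under $(i)$--$(iv)$ every solution in $H^1$ is bounded, is continuous and tends to $0$ at infinity \cite[Section~5]{P}. Hence $Lu=Wu$, where $W=\pm f(x,u)/u$ (and $W=0$ where $u=0$) is bounded and tends to $0$. Lemma~\ref{CT} gives $\Omega_L\subset\Omega_u$. If $(vii)$ holds, then $|W|\le C|u|^\delta$, and (\ref{hyp}) is satisfied with some $r$ depending only on $V$ and $\delta$. Theorem~\ref{linear} gives (a)--(c). For (\ref{twosided}), use $\rho_u(x)\ge\gamma(u)|x|$ in (b), and take $|\eta|=\gamma(u)$ in (c).\eproof

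\begin{rem}\label{nosign}{\em
Assumption $(v)$ and the second half of $(vi)$ were used only for existence.}
\end{rem}

\begin{rem}\label{directions}{\em
Let $x_R$ be a maximum point in (c). Then $|u(x_R)|\ge R^{-m}e^{-\rho_u(x_R)}$, and (b) gives $\rho_u(x_R)-\eta\cdot x_R=O(\log R)$. If $\Omega_u$ has a unique outer unit normal $\nu$ at $\eta$, it follows that $x_R/|x_R|\to\nu$. So the bound (b) is attained, up to a power, in each such direction.}
\end{rem}

\section{Generic nonlinearities}\label{s5}

We use transversality, as in \cite{U}. The difficulty is that a periodic variation of $h$ acts on all the translates of a solution at once. We separate the translates by means of the irregularity of a typical $h$.

Call $h\in C(\T^N)$ {\em rough\/} if there is no ball $X$ and no $\alpha>0$ such that
$$
\int_X|h(x+y)-h(x)|\,dx=O(|y|^\alpha),\qquad y\to0.
$$
Rough functions form a residual set. Indeed, fix a rational ball $X$ and an integer $j\ge1$. The functions for which this integral is at most $j|y|^{1/j}$ for all $|y|\le1$ form a closed set. It has no interior, as one sees by adding $\varepsilon\sin2\pi nx_1$ with large $n$.

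\begin{lemma}\label{separation}
Let $h$ be rough, and let $u\in H^1(\R^N)\setminus\{0\}$ and $w\in H^1_{\mathrm{loc}}(\R^N)$ be real solutions of
$$
Lu=h|u|^{p-2}u,\qquad Lw=(p-1)h|u|^{p-2}w.
$$
Put $u_n=u(\cdot+n)$ and $w_n=w(\cdot+n)$, $n\in\Z^N$. Suppose that the series $\sum_n\|u_n\|_{L^2(X)}^{p-1}\|w_n\|_{L^2(X)}$ converges for every ball $X$, and that $\sum_n|u_n|^{p-2}u_nw_n\equiv0$. Then $w\equiv0$.
\end{lemma}

{\em Proof\/}. For $a\ge p-1$ put $S_a=\sum_n|u_n|^{a-1}u_nw_n$. By the local estimates this series converges in $C^1$ on every ball. We show that $S_a\equiv0$ implies $S_{a+p-2}\equiv0$.

We claim that, in the sense of distributions,
\begin{equation}\label{chain}
\Delta(|u|^{a-1}uw)=\big[(a+1)V-(a+p-1)h|u|^{p-2}\big]|u|^{a-1}uw+\Theta(u,w),
\end{equation}
where
$$
\Theta(u,w)=a(a-1)|u|^{a-3}u\,|\nabla u|^2w+2a|u|^{a-1}\nabla u\cdot\nabla w
$$
and $\Theta=0$ on $\{u=0\}$. To study $\Theta$, fix a ball $X$, and normalize $u$ and $w$ to have unit $L^2$ norm on a larger concentric ball. For $0<t\le1$ multiply $\Delta u$ by $\max(-t,\min(u,t))$ and by a cut-off function, and integrate by parts. This gives $\int_{X\cap\{|u|\le t\}}|\nabla u|^2\le Ct$. Summing over dyadic levels, and using $a>1$, we get
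$$
\int_{X\cap\{0<|u|\le t\}}|u|^{a-2}|\nabla u|^2\,dx\le Ct^{a-1}.
$$
In particular $\Theta$ is locally integrable. So (\ref{chain}) follows from the chain rule for $(u^2+\varepsilon^2)^{(a-1)/2}u$ by dominated convergence.

Now replace $|u|$ by $\max(|u|,t)$ in the formula for $\Theta$. This changes $\Theta$ by $O(t^{a-1})$ in $L^1(X)$, and the new function has $C^{1/2}$ norm $O(t^{-2})$. Take $t=|y|^{1/8}$. On a smaller ball we obtain $\|\Theta(\cdot+y)-\Theta\|_{L^1}\le C|y|^\alpha$ for small $y$, with $\alpha=\min(a-1,2)/8$. The expression $\Theta$ is homogeneous of degree $a$ in $u$ and of degree $1$ in $w$. Hence $T_a=\sum_n\Theta(u_n,w_n)$ converges in $L^1_{\mathrm{loc}}$ and obeys an estimate of the same form on every ball.

If $S_a\equiv0$, summation of the translates of (\ref{chain}) gives
$$
(a+p-1)\,h\,S_{a+p-2}=T_a.
$$
If the $C^1$ function $S_{a+p-2}$ were nonzero at some point, we could divide by it near that point, and $h$ would not be rough. Therefore $S_a\equiv0$ for all $a=p-1+j(p-2)$, $j=0,1,\dots$

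For $n\ne n'$ the function $v=u_n\pm u_{n'}$ satisfies $|\Delta v|\le C|v|$. It is not identically zero, because $u\not\equiv0$ decays. So its zero set is nowhere dense. Near a point where $u\ne0$ only finitely many indices can realize $\max_n|u_n(x)|$. Consequently there is an open set on which this maximum is realized by a single index $n_0$. Divide $S_a$ by $|u_{n_0}|^a$ there and let $j\to\infty$. We find that $w_{n_0}=0$ on this set, and $w\equiv0$ by unique continuation.\eproof

{\em Proof of Theorem~\ref{generic}\/}. By Remark~\ref{nosign}, only the equality $\Omega_u=\Omega_{L_\lambda}$ has to be proved. If $N=1$, then $\im\cF$ consists of two points, and the equality follows from (a) for every $h$. So let $N\ge2$. Suppose that $h$ is rough and that $u\ne0$ solves (\ref{power}) for $\lambda=\lambda_0$, with $\Omega_u\ne\Omega_{L_{\lambda_0}}$. We show that $h$ lies in one of countably many meagre sets. Denote the Fermi variety of $L_\lambda$ by $\cF_\lambda$.

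First we find two conditions that $u$ must satisfy. There is a point $\eta_0\in\Omega_u\cap\partial\Omega_{L_{\lambda_0}}$, and hence $k_0\in\cF_{\lambda_0}$ with $\im k_0=-\eta_0$. Choose a finite set $\Sigma\subset\Omega_{L_{\lambda_0}}$ of rational points such that the interior $\Sigma^\circ$ of its convex hull contains $0$ and $\eta_0/(p-1)$. Choose a ball $O$ about $k_0$, of radius less than $\pi$, with
$$
-\im O\subset\Omega_u\cap(p-1)\Sigma^\circ.
$$
A hypersurface in $\C^N$ has no isolated points. So there are two disjoint discs in $O$ of the form $k(\zeta)=k^1+\zeta k^2$, $|\zeta|\le1$, which meet $\cF_{\lambda_0}$ while their boundary circles do not. By Rouch\'e's theorem we can take $k^1$ and $k^2$ with rational real and imaginary parts. For each disc consider
\begin{equation}\label{psi}
\psi_\lambda(x)=\oint_{|\zeta|=1}\zeta^je^{ik(\zeta)\cdot x}\big[L_\lambda(k(\zeta))^{-1}\phi\big](x)\,d\zeta,
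\end{equation}
where $j\ge0$ is an integer and $\phi=e^{2\pi in\cdot x}$, $n\in\Z^N$. This function is analytic in $\lambda$ near $\lambda_0$, and $L_\lambda\psi_\lambda=0$ by Cauchy's theorem.

For some $j$ and $n$ we have $\psi_{\lambda_0}\ne0$. Indeed, a suitable polynomial in place of $\zeta^j$ leaves the resolvent with exactly one pole, which is simple. By the residue theorem, $\psi_{\lambda_0}$ is a finite sum of joint generalized eigenfunctions of the lattice shifts, with quasimomenta in the disc. So the two discs give two functions that are linearly independent over $\C$. Among their real and imaginary parts choose two, $\psi^1_\lambda$ and $\psi^2_\lambda$, that are independent at $\lambda_0$. Since $-\im O\subset\Omega_u$, integration by parts gives
\begin{equation}\label{orth}
\int h|u|^{p-2}u\,\psi^i_{\lambda_0}\,dx=\int u\,L_{\lambda_0}\psi^i_{\lambda_0}\,dx=0,\qquad i=1,2.
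\end{equation}

Take an open interval $J\ni\lambda_0$ with rational endpoints on which the circles avoid $\cF_\lambda$, the functions $\psi^i_\lambda$ stay independent, $0\notin\sigma(L_\lambda)$ and $\Sigma\subset\Omega_{L_\lambda}$. There are only countably many possible data $(\Sigma,J,\psi^1,\psi^2)$. We now fix one of them.

Let $\varrho(x)=\sum_{\eta\in\Sigma}e^{\eta\cdot x}$. This weight grows exponentially in all directions. By Lemma~\ref{CT}, $L_\lambda$ is an isomorphism from $\varrho^{-1}H^1$ onto $\varrho^{-1}H^{-1}$ for $\lambda\in J$, and our solution $u$ belongs to $\varrho^{-1}H^1$. Since $-\im O\subset(p-1)\Sigma^\circ$, the functions $\varrho^{1-p}\psi^i_\lambda$ belong to $L^p(\R^N)$ and depend smoothly on $\lambda$. Hence
$$
\mathcal M(u,\lambda,h)=\Big(L_\lambda u-h|u|^{p-2}u,\ \Big(-\int h|u|^{p-2}u\,\psi^i_\lambda\,dx\Big)_{i=1,2}\Big)
$$
is a $C^1$ map from $\varrho^{-1}H^1\times J\times C(\T^N)$ to $\varrho^{-1}H^{-1}\times\R^2$. The derivative of the nonlinear term with respect to $u$ is compact. So the derivative of $\mathcal M$ with respect to $(u,\lambda)$ is a Fredholm operator of index $1-2=-1$.

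The zeros of $\mathcal M$ at which the full derivative is onto form a separable $C^1$ manifold. Its projection to $C(\T^N)$ is a Fredholm map of index $-1$. By the Sard--Smale theorem \cite{S}, the critical values of a $C^1$ Fredholm map of nonpositive index on such a manifold form a meagre set. Here all points are critical, so the whole image is meagre.

By (\ref{orth}), our triple $(u,\lambda_0,h)$ is a zero of $\mathcal M$. It remains to see that the derivative is onto there. Its range is closed. Let $(w_0,c_1,c_2)\in\varrho H^1\times\R^2$ annihilate the range, and put $w=w_0+c_1\psi^1_{\lambda_0}+c_2\psi^2_{\lambda_0}$. Variation of $u$ and of $h$ gives, respectively,
$$
L_{\lambda_0}w=(p-1)h|u|^{p-2}w,\qquad\sum_n|u_n|^{p-2}u_nw_n\equiv0.
$$
The summability condition of Lemma~\ref{separation} holds, because the local $L^2$ norms of $\varrho u$ are bounded and those of $\varrho^{1-p}w$ decay exponentially. So $w=0$, and then $L_{\lambda_0}w_0=0$. By duality $L_{\lambda_0}$ is injective on $\varrho H^1$. Thus $w_0=0$, and finally $c_1=c_2=0$.\eproof

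\section{Further results}\label{s6}

Even without genericity, the linear part restricts the possible rates. The next statement is a periodic counterpart of results in \cite{FH,HS}.

\begin{prop}\label{discrete}
There is a set $\Gamma\subset(0,\infty)$, depending only on $V$ and finite in every bounded interval, such that $\gamma(u)\in\Gamma$ for every $u\not\equiv0$ satisfying (\ref{hyp}).
\end{prop}

{\em Proof\/}. For $N=1$ this follows from (a), so let $N\ge2$. Apply Lemma~\ref{pole} with $|\eta_0|=\gamma(u)$. Let $Z$ be the polar set of the meromorphic function $(B\hat g,\phi)/D$ in the tube over $\Omega_u+B_r$. It is an analytic subset of $\cF$ of pure dimension $N-1$. It contains $k_0$ and does not meet the tube over $\Omega_u$. Hence $|\im k|^2$ attains its minimum over $Z$ at $k_0$.

Let $\varpi:Y\to\cF$ be a resolution of singularities \cite{BM}. Thus $Y$ is a complex manifold, $\varpi$ is proper and holomorphic, and $\varpi$ is biholomorphic over the regular part of $\cF$. Take regular points of $\cF$ that lie in $Z$ and tend to $k_0$. Their preimages accumulate at some $y_0\in\varpi^{-1}(k_0)$. In a small connected neighborhood of $y_0$ the analytic set $\varpi^{-1}(Z)$ has interior points, so it fills the neighborhood. Therefore $y_0$ is a critical point of the real analytic function $|\im\varpi|^2$, with critical value $\gamma(u)^2$. A real analytic function takes only finitely many values on the critical points in a compact set \cite{SS}. Since $\re k_0\in K$ and $\varpi$ is proper, the result follows.\eproof

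In the plane the bound in Theorem~\ref{bounded} does not depend on the solution.

\begin{prop}\label{plane}
If $N=2$ and $u\not\equiv0$ satisfies (\ref{hyp}), then $\Omega_u\subset B_{320M/r}$.
\end{prop}

{\em Proof\/}. Put $\varepsilon=r/40$, and suppose that $\eta_0\in\partial\Omega_u$ and $|\eta_0|\ge8M/\varepsilon$. Define $k_0$ and $Z$ for this $\eta_0$ as in the last proof. We use the coordinates $z=k_1+ik_2$, $w=k_1-ik_2$ and the lattice $\mathcal L=2\pi(\Z+i\Z)$. Then $z-\bar w=2i(\eta_1+i\eta_2)$, and the eigenvalues of $(-i\nabla+k)^2$ are $(z+a)(w+\bar a)$, $a\in\mathcal L$. In each product one factor has modulus at least $|\eta|$. On $\cF$ some product has modulus at most $M$.

The $10\varepsilon$-neighborhood of the segment $[\eta_0/2,\eta_0]$ lies in $\Omega_u+B_r$, and $|\eta|\ge2M/\varepsilon$ there. So in the tube over this neighborhood every point of $Z$ satisfies
\begin{equation}\label{cross}
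\min\{\dist(z,\mathcal L),\dist(w,\mathcal L)\}\le\varepsilon/2.
\end{equation}
If $k_0$ lies in a bidisc of radius $\varepsilon$ centered in $\mathcal L\times\mathcal L$, then $Z$ meets the boundary of that bidisc, because $\C^2$ contains no compact curves. So in any case $Z$ has a point with $|\eta-\eta_0|\le2\varepsilon$ at which one coordinate, say $w$, is at distance at least $\varepsilon$ from $\mathcal L$. By (\ref{cross}), $|z-a|\le\varepsilon/2$ at this point for some $a\in\mathcal L$.

Move $w$ along the segment which, for fixed $z$, shifts $\eta$ by $-\eta_0/2$. Go around the discs of radius $\varepsilon$ about $\mathcal L$ along their boundaries, and stop on the boundary if the segment ends inside such a disc. By (\ref{cross}), for $w$ on this path $Z$ has no points with $\varepsilon/2<|z-a|\le\varepsilon$. Consider those $w$ on the path for which $Z$ meets the disc $|z-a|\le\varepsilon/2$. They form a closed set, which is also open by Rouch\'e's theorem. So it contains the end of the path. There we obtain a point of $Z$ with $|\eta-\eta_0/2|<r/4$, and thus $\eta\in\Omega_u$. This is impossible.\eproof

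\begin{rem}\label{example}{\em
Without $(vii)$ estimate (\ref{twosided}) may fail. Let $N=1$, $V=1$, $g(x)=\exp(-|x|+\sqrt{1+|x|})$ and $u=\frac12e^{-|x|}*g$. Then $Lu=g$, and $u$ is positive, even and strictly decreasing for $x>0$. At infinity $u$ is of order $|x|^{1/2}g$, which violates (\ref{twosided}). Choose $c>0$ with $cu^3\le g$.

For $x\in(0,1)\setminus\{1/2\}$ the numbers $u_n=u(x+n)$ are distinct and accumulate only at $0$. Define $f(x,t)$ as $ct^3$ plus a sum of tent functions, the $n$th being centered at $u_n$ and having height $g(x+n)-cu_n^3$. Choose the widths measurably in $x$, so small that the supports are disjoint, the $n$th lies in $[u_n/2,2u_n]$, and the $n$th area is at most $2^{-|n|}c(u_n/2)^4/36$. Extend $f$ periodically in $x$. Then $Lu=f(x,u)$ a.e. Since $3F(x,t)\le ct^4\le tf(x,t)$, condition $(v)$ holds. Condition $(iv)$ holds because $g/u\to0$, and the rest of $(i)$--$(vi)$ is clear.}
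\end{rem}

\section{Gap solitons}\label{s7}

Consider a two-dimensional Kerr photonic crystal with bounded periodic permittivity $\varepsilon(x)\ge\varepsilon_0>0$ and bounded periodic susceptibility $\chi(x)$. Let $\chi$ be either positive everywhere or negative everywhere. In the model of \cite[Section~7]{P}, the amplitude of a standing $E$-mode of frequency $\omega>0$ solves
$$
-\Delta u-\omega^2\varepsilon(x)u=\omega^2\chi(x)u^3,\qquad x\in\R^2.
$$
If $\omega$ lies in a band gap, assumptions $(i)$--$(vii)$ hold with $\delta=1$. So gap solitons exist, and each of them obeys (\ref{twosided}). Its localization length $1/\gamma(u)$ is therefore well defined and positive. By Propositions~\ref{discrete} and \ref{plane} it belongs to a finite set which depends on $\varepsilon$ and $\omega$, but not on $\chi$.

The function $\omega u$ solves (\ref{power}) with $V_0=0$, $V_1=-\varepsilon$, $\lambda=\omega^2$, $h=\chi$ and $p=4$. By Theorem~\ref{generic}, for a generic continuous $\chi$ every gap soliton, at every gap frequency, has
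$$
\gamma(u)=\min\{|\im k|:\ k\in\cF_{\omega^2}\}.
$$
This number is read off from the complex band structure of the linear crystal.

Two questions are not settled here. For $N\ge3$ our proof gives no bound on $\Omega_u$ that is uniform over all solutions. Also, our lower bounds hold on every spherical shell and in the directions of Remark~\ref{directions}, but we have not proved the local estimate $\max_{|y-x|\le1}|u(y)|\ge ce^{-C|x|}$ for all $x$.

\end{document}
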